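\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\RS}{\operatorname{RS}}
\newcommand{\Code}{\mathcal{C}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Linear length PCPs from elementary matrices and Frobenius splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
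\maketitle

\begin{abstract}
A probabilistically checkable proof (PCP) is a proof that can be verified by reading a constant number of its bits. How short such a proof can be is a basic question, and one of the reasons for studying high dimensional expanders of bounded degree. Since the works of Ben-Sasson and Sudan and of Dinur, the best bound for a circuit with $n$ gates has been $n(\log n)^{O(1)}$.

In this work we construct PCPs with a constant number of queries and length $O(n\log n)$. This is \emph{linear in the number of bits of the input}. The factor $\log n$ comes only from wiring the circuit into a fixed expander graph. For constraint systems on that graph, the length is linear in the number of constraints.

The proofs are words in a locally testable code on a square complex, built from the groups of elementary matrices of Kaufman and Oppenheim. We realize the squares of this complex as rational solutions of a system of Frobenius equations. Our main tool is an interpolation and division theorem for such systems, with degree bounds that do not depend on the number of equations. It gives a zero test with constant overhead.
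\end{abstract}

\section{Introduction}

Much of the interest of computer science in high dimensional expanders comes from the hope that they can replace the affine spaces in the proof of the PCP theorem \cite{AS,ALMSS} by geometries of bounded degree. Part of this hope has been realized. High dimensional expansion has led to agreement tests of linear size \cite{DK}, to locally testable codes with constant rate, distance and locality \cite{DELLM,PK}, and to quasi-linear PCPs with small soundness \cite{BMVY}. Kaufman and Oppenheim \cite{KO18,KO21} showed that spectral and cosystolic expanders of bounded degree can be built from elementary matrices over $\F_q[t]$, and their groups have since become a source of codes \cite{DLZ,Mult}.

To the best of our knowledge, these developments have not shortened PCPs with a constant number of queries. The aim of this paper is to do so:

\begin{theorem}[Linear length PCPs, Informal, see also Theorem \ref{circuit thm}]
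Satisfiability of circuits with $n$ gates has a PCP with a constant number of queries and length $O(n\log n)$. In particular, 3SAT has such a PCP whose length is linear in the length of the input.
\end{theorem}

A circuit with $n$ gates can be wired into any expander graph with $Cn\log n$ vertices. The main task is therefore to find one family of expanders on which arbitrary constraints can be checked with constant overhead:

\begin{theorem}[Constant overhead on expanders, Informal, see also Theorem \ref{expander csp thm}]
There is an explicit family of bounded degree expanders such that every constraint system on one of these graphs has a PCP with a constant number of queries and length linear in the size of the graph.
\end{theorem}

\paragraph*{From good codes to short proofs.} An algebraic PCP uses four properties of low degree polynomials. They are locally testable. Their products have low degree. They \emph{interpolate} arbitrary data on a chosen set. Last, a polynomial that vanishes on this set can be \emph{divided} by the equations of the set, and the quotients certify the vanishing \cite{BS08}. High dimensional expansion supplies the first property, and polynomial local codes supply the second. The other two are global statements, and they are the real problem.

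\paragraph*{Interpolation and division from Frobenius splitting.} We obtain both statements by placing the complex inside an algebraic variety in characteristic $2$. The variety is a finite covering of an affine space of fixed dimension, and the number of its sheets tends to infinity. In its coordinate ring, interpolation and division are trivial if no degree bound is required. We then apply a ``square root'' operator that preserves solutions to these problems. It halves the degree up to an additive constant which does not depend on the number of sheets. Iterating it gives solutions of bounded degree.

\subsection{Probabilistically checkable proofs}

It is convenient to state the results as reductions.

\begin{definition}[Gap reduction]
A \emph{gap reduction} for a decision problem is a deterministic polynomial time algorithm that maps each instance to a 3CNF formula, such that for some constant $\varepsilon>0$:
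\begin{enumerate}
\item A yes instance is mapped to a satisfiable formula.
\item A no instance is mapped to a formula in which every assignment violates at least an $\varepsilon$ fraction of the clauses.
\end{enumerate}
The \emph{size} of the reduction is the number of clauses of the formula.
\end{definition}

A gap reduction of size $S$ gives a PCP of length $O(S)$ with perfect completeness and soundness $\frac12$. The proof is an assignment, and the verifier checks a constant number of random clauses. If these are chosen along an expander walk, the verifier uses $\log_2S+O(1)$ random bits.

Polishchuk and Spielman \cite{PS} constructed PCPs of length $n^{1+\delta}$ for every $\delta>0$. The length $n(\log n)^{O(1)}$ was reached by Dinur \cite{Dinur}, building on Ben-Sasson and Sudan \cite{BS08}, and this is the best bound known to us for a constant number of queries. Linear length is known in weaker models: with $n^{\delta}$ queries and a non-uniform verifier \cite{BKKMS}, and with several rounds of interaction \cite{BCGRS}. PCPs based on high dimensional expanders \cite{BMVY} improve the soundness, and keep a polylogarithmic overhead.

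\subsection{Codes on high dimensional expanders}

Good locally testable codes were constructed by Dinur, Evra, Livne, Lubotzky and Mozes \cite{DELLM} and by Panteleev and Kalachev \cite{PK}. The complex in \cite{DELLM} comes from the left and right actions of a group on itself, and is an instance of the balanced product of \cite{BE}. Our complex is also of this kind, and we prove local testability by their local correction method.

In these constructions the rate is bounded by counting constraints. This requires local codes of high rate, whereas multiplication requires local codes of low rate. Dinur, Liu and Zhang \cite{DLZ} brought out this tension for Reed--Solomon codes on coset complexes. Recently, good multiplicative locally testable codes were obtained from coset complexes over matrix algebras \cite{Mult}. These two works are the closest to ours, but we do not use their results. What we add to multiplication is interpolation and division, and these are what the PCP needs.

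\subsection{Interpolation and division in Frobenius systems}

Let $r\geq4$ be a power of $2$. For a vector $\xi$, we write $\xi^{[r]}$ for the vector of the $r$-th powers of its entries. A \emph{Frobenius system} is a system of equations
$$\xi^{[r]}=M(z)\,\xi,\qquad \xi=(\xi_1,\dots,\xi_k),\quad z=(z_1,\dots,z_d),$$
where $M$ and $M^{-1}$ are matrices of polynomials of degree at most $m$. Over each $z$ it has $r^k$ solutions. We define a notion of degree for functions on the solution set and prove:

\begin{theorem}[Informal, see Theorem \ref{frobenius thm} for the formal statement]
Every $\{0,1\}$-valued regular function on the solutions over a coordinate subspace extends to a function of degree $O(dm)$. Every function that vanishes there can be divided by the equations of the subspace, with a loss of $O(dm)$ in the degree. Neither bound depends on $k$.
\end{theorem}

The proof adapts classical ideas. The square root operator is a Frobenius splitting in the sense of Mehta and Ramanathan \cite{MR}. The method of raising to a large power of the characteristic, so that a fixed loss becomes negligible, comes from tight closure \cite{HH}. The independence of $k$ is modelled on Fontaine's ramification bound \cite{Fontaine}. We give direct proofs of all that we need.

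\subsection{Our construction}\label{construction subsec}

Let $r$ be a sufficiently large power of $2$, fixed once and for all, and let $q=r^2$. For $s\geq2$ denote $\Lambda_s=\F_q[t]/\langle t^s\rangle$. Consider the $3\times3$ elementary matrices
$$e_1(a)=e_{1,2}(a),\qquad e_2(a)=e_{2,3}(a),\qquad e_3(a)=e_{3,1}(at),$$
and let $G_s<\SL_3(\Lambda_s)$ be the group generated by $\{e_j(a):a\in\F_q,\ 1\leq j\leq3\}$. This is the variant of the groups of \cite{KO18} used in \cite{DLZ}. For triples $x=(x_1,x_2,x_3)$ and $y=(y_1,y_2,y_3)$, define
$$K(x,y)=e_1(x_1y_1)\,e_2(x_2y_2)\,e_3(x_3y_3),\qquad \kappa(x,y)=K(x^{[r]},y).$$

\begin{definition}[The graph $\Gamma_s$]
The vertices of $\Gamma_s$ are the triples $(i,\ell,g)\in\{0,1\}\times\F_q^3\times G_s$. For every $a,b\in\F_q^3$ and $g\in G_s$ there is an edge, denoted $(a,b,g)$, between $(0,b,g)$ and $(1,a,\kappa(a,b)^{-1}g)$.
\end{definition}

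The graph $\Gamma_s$ is bipartite and $q^3$-regular. We write $|\Gamma_s|=2q^3|G_s|$ for its number of vertices. The square complex is a balanced product of two copies of $\Gamma_s$. Its squares are rational solutions of a Frobenius system with $d=12$, $k=18s$ and $m=O(r)$. The point of the construction is that $m$ is of order $\sqrt q$, so polynomials of degree $O(m)$ over $\F_q$ can be multiplied and tested.

\subsection{New PCPs}

Let $\Sigma=\{0,1\}^3$. A \emph{constraint system} on a graph assigns a predicate on $\Sigma\times\Sigma$ to each edge. It is \emph{satisfiable} if some labelling of the vertices by $\Sigma$ satisfies all the predicates.

\begin{theorem}[First Main Theorem -- constant overhead on expanders]\label{expander csp thm}
Satisfiability of constraint systems on the graphs $\Gamma_s$ has a gap reduction of size $O(|\Gamma_s|)$.
\end{theorem}

\begin{theorem}[Second Main Theorem -- PCPs for circuits]\label{circuit thm}
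Satisfiability of Boolean circuits with $n$ gates of fan-in at most $2$ has a gap reduction of size $O(n\log n)$.
\end{theorem}

\begin{corollary}\label{final coro}
\begin{enumerate}
\item 3SAT has a PCP with perfect completeness, soundness $\frac12$, a constant number of queries and length $O(N)$. Here $N$ is the number of bits of the input, with variable names written in binary with a fixed width.
\item Assume the Exponential Time Hypothesis. There are $\varepsilon,\delta>0$ such that no algorithm with running time $O(2^{\delta S/\log S})$ distinguishes satisfiable 3CNF formulas with $S$ clauses from those in which every assignment violates at least $\varepsilon S$ clauses.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not obtain size $O(n)$ for arbitrary circuits with $n$ gates, and so we do not derive Gap-ETH from ETH. The remaining logarithm enters only in Lemma \ref{minor lemma}. We make no attempt to optimize the constants, which are very large.
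\end{remark}

\subsection{Organization of the paper}
In Section \ref{notations sec}, we fix notations and recall two results on polynomial codes. In Section \ref{frobenius sec}, we prove the interpolation and division theorem. In Section \ref{expander sec}, we show that the graphs $\Gamma_s$ are expanders. In Section \ref{codes sec}, we define the square complex and show that its codes are locally testable. In Section \ref{realization sec}, we realize the complex in a Frobenius system. In Sections \ref{csp sec} and \ref{circuits sec}, we prove the two main theorems.

\section{Definitions and notations for graphs and codes}\label{notations sec}

All averages and inner products are taken with respect to uniform probability measures, and $\dist$ denotes the relative Hamming distance.

A regular bipartite graph is a \emph{$\lambda$-expander} if $\|T-J\|\leq\lambda$. Here $T$ maps a function on one side to its averages over neighbors, and $J$ maps it to its mean. Let $W$ be the operator of averaging over neighbors on the whole vertex set. Then every real function $h$ satisfies
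\begin{equation}\label{mixing eq}
\langle h,Wh\rangle\leq(\E h)^2+\lambda\,\E h^2.
\end{equation}
For a set of vertices $S$, let $\partial S$ be the set of vertices outside $S$ that have a neighbor in $S$. Suppose that $\lambda\leq\frac18$ and that $S$ contains at most $\frac34$ of the vertices. Applying (\ref{mixing eq}) to its indicator gives
\begin{equation}\label{vertex exp eq}
|\partial S|\geq |S|/8.
\end{equation}

Let $\RS_D^{\,l}$ be the space of functions $\F_q^l\to\F_q$ given by polynomials of degree at most $D$ in each variable. If $D\leq q/8$, its relative distance is at least $(7/8)^l$. We use two known theorems.

\begin{theorem}[Polishchuk and Spielman \cite{PS}]\label{PS thm}
Let $D\leq q/8$ and $f_1,f_2:\F_q^2\to\F_q$. Assume that $f_i$ has degree at most $D$ on each line in direction $i$, and that $\dist(f_1,f_2)<\frac1{16}$. Then there is $w\in\RS_D^2$ with $\dist(f_1,w)\leq2\dist(f_1,f_2)$.
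\end{theorem}

\begin{theorem}[Viderman \cite{Viderman}]\label{Viderman thm}
Let $l\geq3$ and let $C$ be a linear code of relative distance at least $\delta>0$. There is a constant $A$, depending only on $l$ and $\delta$, such that every word $f$ satisfies $\dist(f,C^{\otimes l})\leq A\,\E_H\dist(f|_H,C^{\otimes(l-1)})$. The average is over the axis parallel hyperplanes $H$.
\end{theorem}

\begin{corollary}\label{tensor coro}
There is an absolute constant $C_0\geq1$ with the following property. Let $D\leq q/8$ and $f_1,f_2:\F_q^3\times\F_q^3\to\F_q$. Assume that all the rows of $f_1$ and all the columns of $f_2$ are in $\RS_D^3$. Then there is $w\in\RS_D^6$ such that
$$\Pr_{\text{row}}[w\neq f_1\text{ on the row}]+\Pr_{\text{column}}[w\neq f_2\text{ on the column}]\leq C_0\dist(f_1,f_2).$$
\end{corollary}

\begin{proof}
For $f:\F_q^l\to\F_q$, let $\varepsilon_i(f)$ be the average distance of $f$ from $\RS_D^1$ on the lines in direction $i$. Theorem \ref{PS thm} gives $\dist(f,\RS_D^2)\leq16(\varepsilon_1(f)+\varepsilon_2(f))$ for $l=2$. By Theorem \ref{Viderman thm} and induction on $l$, there is an absolute constant $A$ with $\dist(f,\RS_D^6)\leq A\sum_i\varepsilon_i(f)$ for $l=6$.

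Let $\varepsilon=\dist(f_1,f_2)$. Three of the numbers $\varepsilon_i(f_1)$ vanish and the other three are at most $\varepsilon$. Hence some $w\in\RS_D^6$ is within distance $3A\varepsilon$ of $f_1$, and within distance $(3A+1)\varepsilon$ of $f_2$. A row on which $w\neq f_1$ contains at least a $(7/8)^3$ fraction of differences, and the same holds for columns and $f_2$.
\end{proof}

We now fix $r$ to be a power of $2$ with $r\geq\max\{2^{18},60C_0\}$.

\section{Interpolation and division in Frobenius systems}\label{frobenius sec}

In this section $\F_q$ is any finite field of characteristic $2$ and $r\geq4$ is any power of $2$. Denote $P=\F_q[z_1,\dots,z_d]$. Let $M\in\GL_k(P)$, and assume that all the entries of $M$ and $M^{-1}$ have total degree at most $m$, where $m\geq1$. Define
$$R=P[\xi_1,\dots,\xi_k]\big/\big\langle\xi^{[r]}-M\xi\big\rangle.$$
The leading terms $\xi_i^r$ of the equations are pairwise coprime. Hence $R$ is a free $P$-module of rank $r^k$, with a basis consisting of the monomials in $\xi$ whose exponents are less than $r$. The Jacobian matrix of the equations with respect to $\xi$ is $M$, so $R$ is finite \'etale over $P$. We use three standard consequences. The ring $R$ is reduced. The trace form of $R$ over $P$ is a perfect pairing. Every derivation from $P$ to an $R$-module extends uniquely to $R$. In particular, $\partial/\partial z_i$ extends to a derivation $\partial_i$ of $R$.

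\begin{definition}[Degree]
Let $\Omega$ be the completion of an algebraic closure of $\F_q((\theta))$, and let $\rho=|\theta|^{-1}>1$. A \emph{point} is an $\F_q$-algebra homomorphism $p:R\to\Omega$ such that $|p(z_i)|\leq\rho$ for every $i$. For $f\in R$, define
$$\deg f=\log_\rho\ \sup_p|p(f)|,$$
where the supremum is over all points.
\end{definition}

For $J\subseteq\{1,\dots,d\}$ and $b\in\F_q^d$, the \emph{flat} $E=E_{J,b}$ is the subspace defined by $z_j=b_j$ for $j\in J$. We denote by $I_E$ the ideal of $R$ generated by $\{z_j-b_j:j\in J\}$. The main result of this section is:

\begin{theorem}\label{frobenius thm}
Let $c=d(4m+1)$ and let $E=E_{J,b}$ be a flat.
\begin{enumerate}
\item \textbf{Interpolation:} Every idempotent of $R/I_E$ has a lift to $R$ of degree at most $c+1$.
\item \textbf{Division:} Every $f\in I_E$ can be written as $f=\sum_{j\in J}(z_j-b_j)f_j$, where $f_j\in R$ and $\deg f_j\leq\deg f+c+1$.
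\item \textbf{Computation:} Fix $q,r,d,m$. Given any lift of the idempotent as a polynomial in $z,\xi$ of total degree $O(k)$, a lift as in (1) can be computed in time $2^{O(k)}$.
\end{enumerate}
\end{theorem}

We will need three lemmas. Below, the norm of a vector or a matrix is the maximum of the norms of its entries. The residue field of $\Omega$ is infinite, so for a convergent power series $\sum a_\nu w^\nu$ and a radius $\eta\in|\Omega^\times|$,
\begin{equation}\label{gauss eq}
\sup_{|w_i|\leq\eta}\Big|\sum a_\nu w^\nu\Big|=\max_\nu|a_\nu|\eta^{|\nu|}.
\end{equation}

\begin{lemma}\label{degree lemma}
\begin{enumerate}
\item $\deg\xi_i\leq m$ for every $i$.
\item $\deg(f+f')\leq\max\{\deg f,\deg f'\}$, $\deg(ff')\leq\deg f+\deg f'$ and $\deg f^2=2\deg f$. In particular, $\deg f<\infty$ for every $f\in R$.
\item On $P$, the degree is the total degree. Also, $\deg\Tr_{R/P}(f)\leq\deg f$.
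\item Let $\sigma:R\to\F_q[w_1,\dots,w_l]$ be an $\F_q$-algebra homomorphism that sends each $z_i$ to a constant or to one of the variables. Then $\sigma(f)$ has total degree at most $\deg f$.
\end{enumerate}
\end{lemma}

\begin{proof}
At every point, $|\xi|^r=|M\xi|\leq\rho^m|\xi|$, which proves (1). Part (2) is immediate. Every non-zero element of $\F_q$ has absolute value $1$. By (\ref{gauss eq}), the supremum of a polynomial over $\F_q$ on the polydisc of radius $\rho$ is therefore $\rho$ raised to its total degree. Each element of this polydisc has $r^k$ points above it, and the value of the trace there is the sum of the values at these points. This proves (3). For (4), compose $\sigma$ with evaluation at any $w$ with $|w_i|\leq\rho$. The result is a point.
\end{proof}

The next lemma is the reason that $k$ does not appear in the bounds. It says that all the sheets of the covering are analytic on discs of the same radius.

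\begin{lemma}\label{cauchy lemma}
For every $f\in R$ and every $i$, $\deg\partial_if\leq\deg f+4m$.
\end{lemma}

\begin{proof}
Fix a point $p$, and let $z^0=p(z)$ and $\xi^0=p(\xi)$. Let $\eta=\rho^{-4m}$. Let $\mathcal T$ be the Banach algebra of power series in one variable $\tau$ over $\Omega$ that converge for $|\tau|\leq\eta$, with the norm (\ref{gauss eq}). Denote by $z^\tau$ the result of adding $\tau$ to the $i$-th coordinate of $z^0$. Then
$$\|M(z^\tau)^{-1}\|\leq\rho^m,\qquad\|M(z^\tau)-M(z^0)\|\leq\rho^m\eta,\qquad|\xi^0|\leq\rho^m.$$
Since raising to the power $r$ is additive, $\xi^0+w$ solves the system over $z^\tau$ if and only if $w$ is a fixed point of
$$\Psi(w)=M(z^\tau)^{-1}\Big(w^{[r]}-\big(M(z^\tau)-M(z^0)\big)\xi^0\Big).$$
For $w,w'\in\mathcal T^k$ of norm at most $\rho^{-m}$,
$$\|\Psi(w)\|\leq\max\{\rho^{m-rm},\rho^{3m}\eta\}\leq\rho^{-m},\qquad\|\Psi(w)-\Psi(w')\|\leq\rho^m\|w-w'\|^r\leq\rho^{-m}\|w-w'\|.$$
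Thus $\Psi$ has a fixed point $w$ in this ball. It vanishes at $\tau=0$, since $\Psi$ preserves the closed set of vectors that vanish there.

We obtain a homomorphism $\iota:R\to\mathcal T$ with $\iota(z)=z^\tau$ and $\iota(\xi)=\xi^0+w$. Its value at $\tau=0$ is $p$, and its value at every $|\tau|\leq\eta$ is a point. Hence $\|\iota(f)\|\leq\rho^{\deg f}$. The derivations $\iota\circ\partial_i$ and $\frac{d}{d\tau}\circ\iota$ agree on $P$, so they agree on $R$. Therefore $p(\partial_if)$ is the coefficient of $\tau$ in $\iota(f)$, and $|p(\partial_if)|\leq\rho^{\deg f}/\eta$.
\end{proof}

\begin{lemma}\label{splitting lemma}
For every $b\in\F_q^d$ there is an additive map $\varphi:R\to R$ such that for all $a,f\in R$:
\begin{enumerate}
\item $\varphi(1)=1$ and $\varphi(a^2f)=a\varphi(f)$.
\item $\varphi\big((z_j-b_j)f\big)\in(z_j-b_j)R$ for every $j$.
\item $\deg\varphi^e(f)\leq c+2^{-e}\deg f$ for every $e\geq1$.
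\end{enumerate}
\end{lemma}

\begin{proof}
Since $\xi=M^{-1}\xi^{[r]}$ and $r$ is even, the squares span $R$ over $P$. The field $\F_q$ is perfect and sums of squares are squares. Hence every $f\in R$ can be written as
$$f=\sum_{\alpha\in\{0,1\}^d}f_\alpha^2\,(z-b)^\alpha,\qquad f_\alpha\in R.$$
Derivations vanish on squares, so
\begin{equation}\label{cartier eq}
\partial_1\cdots\partial_d\big((z_1-b_1)\cdots(z_d-b_d)f\big)=f_0^2.
\end{equation}
As $R$ is reduced, $f_0$ is determined by $f$. Define $\varphi(f)=f_0$. Additivity and (1) are clear. Multiplying the expansion by $z_j-b_j$ gives $\varphi((z_j-b_j)f)=(z_j-b_j)f_\alpha$, where $\alpha$ is the $j$-th unit vector. This proves (2). By (\ref{cartier eq}) and Lemma \ref{cauchy lemma},
$$2\deg\varphi(f)\leq\deg f+d+4md=\deg f+c,$$
and (3) follows by induction on $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{frobenius thm}]
Let $\varphi$ be the map of Lemma \ref{splitting lemma} for $b$. It satisfies $\varphi(I_E)\subseteq I_E$.

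\textbf{Interpolation:} Let $f$ be any lift of the idempotent. Then $f\equiv f^2$ modulo $I_E$, so $\varphi(f)\equiv\varphi(f^2)=f$. Thus $\varphi^e(f)$ is a lift for every $e$. Its degree is at most $c+1$ as soon as $2^e\geq\deg f$.

\textbf{Division:} Let $(\beta_\mu)$ be a basis of $R$ over $P$, and let $(\beta_\mu^*)$ be the dual basis for the trace form. Let $L\geq0$ bound the degrees of all these elements. The number $L$ may depend on $k$. Let $Q=2^e$ and write
$$f^Q=\sum_\mu p_\mu\beta_\mu,\qquad p_\mu=\Tr(f^Q\beta_\mu^*),\qquad\deg p_\mu\leq Q\deg f+L.$$
Since $f\in I_E$, we have $f^Q\in\sum_{j\in J}(z_j-b_j)^QR$. By the $P$-linearity of the trace, $p_\mu\in\sum_{j\in J}(z_j-b_j)^QP$. This is a monomial ideal in the variables $z-b$. Sorting the monomials of $p_\mu$ gives $p_\mu=\sum_{j\in J}(z_j-b_j)^Qp_{\mu,j}$ with $\deg p_{\mu,j}\leq\deg p_\mu$. Therefore
$$f^Q=\sum_{j\in J}(z_j-b_j)^QH_j,\qquad H_j=\sum_\mu p_{\mu,j}\beta_\mu,\qquad\deg H_j\leq Q\deg f+2L.$$
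Applying $\varphi^e$ gives $f=\sum_{j\in J}(z_j-b_j)\varphi^e(H_j)$, and $\deg\varphi^e(H_j)\leq c+\deg f+2L/Q$. It remains to take $Q\geq2L$.

\textbf{Computation:} A polynomial in $z,\xi$ of total degree $O(k)$ has $2^{O(k)}$ monomials. It is reduced to the monomial basis by the substitutions $\xi_i^r\mapsto(M\xi)_i$. Each substitution lowers the degree in $\xi$ and raises the degree in $z$ by at most $m$. Processing the monomials in decreasing order of their degree in $\xi$, the reduction takes time $2^{O(k)}$.

Let $f$ be reduced, with degree $\Delta=O(k)$ in $z$. Substituting $\xi=M^{-1}\xi^{[r]}$ gives $f=\sum_\nu p_\nu(z)\,\xi^{r\nu}$, with $|\nu|\leq rk$ and $\deg p_\nu\leq\Delta+mrk$. Then $\varphi(f)=\sum_\nu\varphi(p_\nu)\,\xi^{r\nu/2}$, and $\varphi(p_\nu)$ is read off from the expansion of $p_\nu$ in powers of $z-b$. After reduction, the degree in $z$ is at most $\frac12(\Delta+mrk+mr^2k)$. So it remains $O(k)$ under iteration, and each iteration takes time $2^{O(k)}$. The initial lift has $\deg f=O(k)$ by Lemma \ref{degree lemma}, so $O(\log k)$ iterations suffice.
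\end{proof}

\section{Expander graphs arising from elementary matrices}\label{expander sec}

We return to the notations of Section \ref{construction subsec}. The estimate for the three subgroups below is the angle method of \cite{DJ,EJ}, as used in \cite{KO18}.

\begin{proposition}\label{expander prop}
For every $s\geq2$, it holds that $q^s\leq|G_s|\leq q^{9s}$ and $|G_{s+1}|\leq q^9|G_s|$. The graph $\Gamma_s$ is a $\lambda$-expander with $\lambda=15/r$.
\end{proposition}

\begin{proof}
If $e_{1,2}(f)\in G_s$, then $G_s$ contains $e_{1,3}(f)=[e_{1,2}(f),e_{2,3}(1)]$. It also contains $e_{3,2}(t)=[e_{3,1}(t),e_{1,2}(1)]$, and thus $e_{1,2}(ft)=[e_{1,3}(f),e_{3,2}(t)]$. Hence $e_{1,2}(\Lambda_s)\subseteq G_s$, which gives the lower bound. The upper bounds follow by counting matrices.

Let $\pi$ be the left regular representation of $G_s$. Let $P_j$ be the projection on the vectors fixed by $e_j(\F_q)$, and let $Q_j=1-P_j$. For $i\neq j$, the subgroups $e_i(\F_q)$ and $e_j(\F_q)$ generate a Heisenberg group over $\F_q$. In its one dimensional representations, $P_i$ and $P_j$ are $0$ or $1$. Its other irreducible representations act on $\ell^2(\F_q)$, with one subgroup acting by translations and the other by multiplication by characters. There $P_i$ and $P_j$ project on the constants and on a delta function, so $\|P_iP_j\|=q^{-1/2}=1/r$. It follows that
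$$\|P_iP_j-P_jP_i\|\leq 2/r,\qquad(Q_i+Q_j)^2\geq(1-1/r)(Q_i+Q_j).$$
Let $\Delta=Q_1+Q_2+Q_3$. Summing the second inequality over the three pairs gives $\Delta^2\geq(1-2/r)\Delta$. The kernel of $\Delta$ consists of the constants, so $\Delta\geq\frac12$ on their orthogonal complement. The first inequality gives $\|\Delta P_1P_2P_3\|\leq6/r$. Thus $P_1P_2P_3$ is within $12/r$ of the projection on the constants.

Identify the functions on each side of $\Gamma_s$ with $\ell^2(\F_q)^{\otimes3}\otimes\ell^2(G_s)$. Then $(Tf)(b)=\E_a\pi(\kappa(a,b))f(a)$. Hence $T=T_1T_2T_3$, where
$$(T_jf)(\dots,b_j,\dots)=\E_{a_j}\,\pi\big(e_j(a_j^rb_j)\big)f(\dots,a_j,\dots).$$
Decompose $\ell^2(G_s)$ according to the characters $\chi$ of $e_j(\F_q)$. On the part corresponding to $\chi$, the operator $T_j$ is the matrix $\big(\chi(a^rb)/q\big)_{b,a}$ acting on the $j$-th factor. This is the averaging operator $J_j$ if $\chi$ is trivial, and it has norm $1/r$ otherwise. Therefore $\|T_j-J_j\otimes P_j\|\leq1/r$, and $\|T-J\|\leq3/r+12/r$.
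\end{proof}

\section{Locally testable codes on a square complex}\label{codes sec}

\begin{definition}[The complex $X_s$]
A \emph{square} is a pair $(z,g)$, where $z=(x,y,x',y')\in(\F_q^3)^4$ and $g\in G_s$. Denote $\ell_0=y$, $\ell_1=x$, $\ell_0'=y'$ and $\ell_1'=x'$. For $i,j\in\{0,1\}$, the \emph{corner of type $(i,j)$} of the square is
$$\big(i,\ j,\ \ell_i,\ \ell_j',\ \kappa(x,y)^{-i}\,g\,\kappa(x',y')^{j}\big).$$
The \emph{vertices} of $X_s$ are the elements of $\{0,1\}^2\times\F_q^3\times\F_q^3\times G_s$. In every square, the corners of types $(0,j)$ and $(1,j)$ are joined by a \emph{horizontal edge}, and those of types $(i,0)$ and $(i,1)$ by a \emph{vertical edge}.
\end{definition}

A vertex fixes one of the blocks $x,y$ and one of the blocks $x',y'$. The squares at this vertex are parametrized by the two remaining blocks, so they form an array $\F_q^3\times\F_q^3$. The rows of this array correspond to the horizontal edges at the vertex, and the columns to the vertical edges. The squares containing an edge are parametrized by the same block at both of its ends.

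The horizontal edges form $2q^3$ disjoint copies of $\Gamma_s$, one for each $(j,\ell_j')$. The same holds for the vertical edges, after inverting the group coordinate. Let $W$ and $W'$ be the operators of averaging over horizontal and vertical neighbors. Applying (\ref{mixing eq}) in each copy shows that every $h\geq0$ satisfies
\begin{equation}\label{complex mixing eq}
\langle h,Wh\rangle,\ \langle h,W'h\rangle\ \leq\ \lambda\,\E h^2+2q^3(\E h)^2.
\end{equation}

\begin{definition}[The codes]
The code $\Code_D$ consists of the functions from the squares to $\F_q$ whose restriction to the array of every vertex is in $\RS_D^6$.
\end{definition}

The pointwise product of a word of $\Code_D$ and a word of $\Code_{D'}$ is in $\Code_{D+D'}$. The twelve coordinates $z_j$ are in $\Code_1$.

\begin{theorem}\label{ltc thm}
Let $D\leq q/8$.
\begin{enumerate}
\item The relative distance of $\Code_D$ is at least $1/(20q^3)$.
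\item Let $f$ be a function on the squares whose restriction is not in $\RS_D^6$ for an $\varepsilon$ fraction of the vertices. Then $\dist(f,\Code_D)\leq32C_0q^6\varepsilon$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Distance:} Let $w\in\Code_D$ be non-zero, and let $h$ be the indicator of the vertices at which the restriction of $w$ is non-zero. At such a vertex, at least a $(7/8)^3>\frac12$ fraction of the rows are non-zero. Hence $h\leq2Wh$, and (\ref{complex mixing eq}) gives $\E h\leq2\lambda\E h+4q^3(\E h)^2$. As $\lambda\leq\frac14$, we get $\E h\geq1/(8q^3)$. The relative weight of $w$ is at least $(7/8)^6\,\E h\geq1/(20q^3)$.

\textbf{Testability:} For each vertex $v$, let $w_v$ be the restriction of $f$ if it is in $\RS_D^6$, and let $w_v=0$ otherwise. Call an edge $\{u,v\}$ \emph{disputed} if $w_u$ and $w_v$ differ on some square containing it. If $V$ is the vertex set, there are at most $2q^3\varepsilon|V|$ disputed edges. As long as possible, replace one $w_v$ by another word of $\RS_D^6$ so that the number of disputed edges decreases. This changes at most $2q^3\varepsilon|V|$ vertices.

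At the end, let $h(v)$ be the fraction of disputed horizontal edges at $v$ plus the fraction of disputed vertical edges at $v$. Then $\E h\leq4\varepsilon$. We claim that
\begin{equation}\label{local min eq}
h\leq C_0(Wh+W'h).
\end{equation}
Fix $v$. Fill each row of its array with the values given by the other end of the corresponding edge, and call the result $f_1$. Define $f_2$ in the same way using the columns. No replacement of $w_v$ reduces the number of disputed edges, so Corollary \ref{tensor coro} gives $h(v)\leq C_0\dist(f_1,f_2)$.

If $f_1\neq f_2$ on a square, then the two corners adjacent to $v$ disagree on it. Hence one of the two edges of the square that do not contain $v$ is disputed. For a random square at $v$, the vertical one among these edges is a random vertical edge at a random horizontal neighbor of $v$. It is disputed with probability at most $(Wh)(v)$. Similarly, the horizontal one is disputed with probability at most $(W'h)(v)$. This proves (\ref{local min eq}).

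Take the inner product of (\ref{local min eq}) with $h$. By (\ref{complex mixing eq}) and $2C_0\lambda\leq\frac12$, we get $\E h^2\leq8C_0q^3(\E h)^2$. The non-zero values of $h$ are at least $q^{-3}$, so $\E h^2\geq q^{-3}\E h$. Thus either $\E h\geq1/(8C_0q^6)$ or $h=0$. In the first case $32C_0q^6\varepsilon\geq1$ and there is nothing to prove. In the second case the words $w_v$ glue to a word of $\Code_D$. This word agrees with $f$ on the arrays of all but a $(2q^3+1)\varepsilon$ fraction of the vertices.
\end{proof}

\section{The square complex and a Frobenius system}\label{realization sec}

In this section we construct many words of $\Code_D$ with $D=O(r)$. Let $P=\F_q[z]$, where $z=(x,y,x',y')$ now consists of twelve variables. For a matrix over $O[t]/\langle t^s\rangle$, where $O$ is an $\F_q$-algebra, the superscript $[r]$ means that the coefficients in $O$ are raised to the power $r$ while $t$ is left fixed. This operation respects sums and products of matrices. Denote
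$$A=K(x,y^{[r]}),\qquad B=K(x^{[r]},y),\qquad A'=K(x',y'^{[r]}),\qquad B'=K(x'^{[r]},y').$$
Let $\bg,\bh$ be two unknown $3\times3$ matrices of polynomials in $t$ modulo $t^s$. Their $18s$ coefficients form the vector $\xi$. Consider the equations
\begin{equation}\label{system eq}
\bg^{[r]}=A\,\bh\,A'^{-1},\qquad\bh^{[r]}=B^{-1}\bg\,B'.
\end{equation}
The entries of $A,B,A',B'$ and of their inverses have degree at most $3(r+1)$ in $z$. Hence (\ref{system eq}) is a Frobenius system with
$$d=12,\qquad k=18s,\qquad m=6(r+1),\qquad c=288r+300.$$
Let $R$ be its ring. The rank of $R$ over $P$ is $r^{18s}=|\Mat_3(\Lambda_s)|$.

\begin{remark}
Eliminating $\bh$ turns (\ref{system eq}) into a Lang type equation for $\bg^{[q]}$, whose coefficients have degree of order $q$. Theorem \ref{frobenius thm} would then give degrees larger than $q$, which are useless. Splitting the equation into two steps is what lowers the degree to order $\sqrt q$.
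\end{remark}

We say that a flat has \emph{type $(i,j)$} if it fixes the blocks $\ell_i$ and $\ell_j'$, and possibly further coordinates. For a flat $E$, let $\F_q[E]$ be the polynomial ring in its free coordinates.

\begin{proposition}\label{split prop}
Let $E$ be a flat of type $(i,j)$. For every $\gamma\in\Mat_3(\Lambda_s)$, the formulas
$$\bg=B^i\gamma B'^{-j},\qquad\bh=A^{-1}\bg^{[r]}A'$$
define a homomorphism $\sigma_\gamma:R\to\F_q[E]$. Together, these induce an isomorphism
$$R/I_E\cong\prod_{\gamma\in\Mat_3(\Lambda_s)}\F_q[E].$$
Each idempotent of this product has an explicit lift, which is a polynomial in $z,\xi$ of total degree $O(s)$.
\end{proposition}

\begin{proof}
The first equation of (\ref{system eq}) holds by the choice of $\bh$. The second is then equivalent to
\begin{equation}\label{lang eq}
\bg^{[q]}=A^{[r]}B^{-1}\,\bg\,B'\big(A'^{[r]}\big)^{-1}.
\end{equation}
Note that $A^{[r]}=K(x^{[r]},y^{[q]})$. If $i=0$, then $y\in\F_q^3$ on $E$, so $A^{[r]}=B$. If $i=1$, then $x\in\F_q^3$ on $E$, so $A^{[r]}=B^{[q]}$. In both cases $A^{[r]}B^{-1}B^i=(B^i)^{[q]}$. In the same way, $B'^{-j}B'(A'^{[r]})^{-1}=(B'^{-j})^{[q]}$. Since $\gamma^{[q]}=\gamma$, equation (\ref{lang eq}) holds.

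Let $\zeta_1,\dots,\zeta_{9s}\in R$ be the coefficients of $B^{-i}\bg B'^j$. The map $\sigma_\gamma$ sends them to the coefficients $\gamma_1,\dots,\gamma_{9s}\in\F_q$ of $\gamma$. Hence $\prod_\mu\big(1-(\zeta_\mu-\gamma_\mu)^{q-1}\big)$ is sent to $1$ by $\sigma_\gamma$ and to $0$ by all the other maps. Sums of these products give the required lifts. They also show that the map from $R/I_E$ to the product is onto. Both sides are free $\F_q[E]$-modules of the same rank, so this map is an isomorphism.
\end{proof}

Taking $E=\{z\}$ and type $(0,0)$, we see that every square $(z,g)$ defines a homomorphism $R\to\F_q$ with $\bg=g$. Evaluating at all the squares gives an $\F_q$-algebra homomorphism $\ev$ from $R$ to the functions on the squares.

\begin{corollary}\label{ev coro}
If $\deg f\leq D$, then $\ev(f)\in\Code_D$.
\end{corollary}

\begin{proof}
Fix a vertex $(i,j,\ell,\ell',\gamma)$, and let $E$ be the flat $\{\ell_i=\ell,\ \ell_j'=\ell'\}$. The squares at this vertex are the pairs $(z,\kappa(x,y)^i\gamma\kappa(x',y')^{-j})$ with $z\in E$. Since $B=\kappa(x,y)$ and $B'=\kappa(x',y')$, the restriction of $\ev(f)$ to them is given by the polynomial $\sigma_\gamma(f)$. By Lemma \ref{degree lemma}(4), its total degree is at most $D$.
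\end{proof}

\section{New PCPs for constraint systems on expanders}\label{csp sec}

We are now ready to prove Theorem \ref{expander csp thm}. Denote $D=8(c+1)$. Since $r\geq2^{18}$, it holds that $7D\leq q/8$.

We find $\Gamma_s$ inside the part of $X_s$ where $x'=y'=0$. For $a,b\in\F_q^3$, define the flats
$$E_{0,b}=\{y=b,\ x'=y'=0\},\qquad E_{1,a}=\{x=a,\ x'=y'=0\},\qquad E_{a,b}=\{(a,b,0,0)\}.$$
We regard $E_{i,\ell}$ as a flat of type $(i,0)$, and $E_{a,b}$ as a flat of type $(0,0)$. To a vertex $(i,\ell,\gamma)$ of $\Gamma_s$ we attach the set of squares
$$S_{i,\ell,\gamma}=\{(z,\kappa(x,y)^i\gamma):z\in E_{i,\ell}\}.$$
This set is a column in the array of the vertex $(i,0,\ell,0,\gamma)$ of $X_s$. It corresponds to the factor $\gamma$ of $R/I_{E_{i,\ell}}$ in Proposition \ref{split prop}. To an edge $(a,b,g)$ of $\Gamma_s$ we attach the square $((a,b,0,0),g)$. This square lies in the sets attached to both ends of the edge.

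\begin{proof}[Proof of Theorem \ref{expander csp thm}]
Fix a constraint system on $\Gamma_s$. Let $\omega_1,\omega_2,\omega_3$ and $\omega_4,\omega_5,\omega_6$ be the bits of the labels at the ends of an edge in sides $0$ and $1$. Write the constraint of the edge $(a,b,g)$ as a multilinear equation over $\F_2$:
$$\sum_{U\subseteq\{1,\dots,6\}}\chi_{a,b,U}(g)\prod_{\mu\in U}\omega_\mu=0.$$

\textbf{Preprocessing:} Extend each $\chi_{a,b,U}:G_s\to\{0,1\}$ by zero to $\Mat_3(\Lambda_s)$. By Proposition \ref{split prop}, this is an idempotent of $R/I_{E_{a,b}}$. Using Theorem \ref{frobenius thm}, compute a lift $\widetilde\chi_{a,b,U}\in R$ of degree at most $c+1$, and the word $\ev(\widetilde\chi_{a,b,U})\in\Code_{c+1}$. This takes time $2^{O(s)}$, and so does the construction of $G_s$ and $X_s$. By Proposition \ref{expander prop}, this is polynomial in $|\Gamma_s|$.

\textbf{The proof string:} It consists of the following functions from the squares to $\F_q$:
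\begin{itemize}
\item A function $u_{i,\ell,\mu}$ for each $i\in\{0,1\}$, $\ell\in\F_q^3$ and $\mu\in\{1,2,3\}$.
\item A function $f_{i,\ell,\mu,j}$ for each such $i,\ell,\mu$ and each coordinate $z_j$ that is fixed on $E_{i,\ell}$.
\item A function $f_{a,b,j}$ for each $a,b\in\F_q^3$ and $1\leq j\leq12$.
\end{itemize}
The number $L$ of these functions depends only on $q$. For a coordinate $z_j$ that is fixed on a flat $E$, write $z_j(E)$ for its value. For fixed $a,b$, denote $(\omega_1,\dots,\omega_6)=(u_{0,b,1},u_{0,b,2},u_{0,b,3},u_{1,a,1},u_{1,a,2},u_{1,a,3})$. The functions are supposed to satisfy the identities
\begin{align}
u_{i,\ell,\mu}^2-u_{i,\ell,\mu}&=\sum_j\big(z_j-z_j(E_{i,\ell})\big)f_{i,\ell,\mu,j}&&\text{for all }i,\ell,\mu,\label{boolean eq}\\
\sum_U\ev(\widetilde\chi_{a,b,U})\prod_{\mu\in U}\omega_\mu&=\sum_j\big(z_j-z_j(E_{a,b})\big)f_{a,b,j}&&\text{for all }a,b.\label{constraint eq}
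\end{align}

\textbf{The tests:} There is one test for each square. It checks all the identities (\ref{boolean eq}) and (\ref{constraint eq}) at this square. It also checks that each of the $L$ functions is in $\RS_D^6$ on the arrays of the four corners of the square. There are $q^{12}|G_s|=O(|\Gamma_s|)$ tests, and each reads a constant number of bits.

\textbf{Completeness:} Take a satisfying labelling. For each $i,\ell,\mu$, consider the function that sends $\gamma\in G_s$ to the $\mu$-th bit of the label of $(i,\ell,\gamma)$, and sends all other $\gamma\in\Mat_3(\Lambda_s)$ to $0$. It is an idempotent of $R/I_{E_{i,\ell}}$. By interpolation, it has a lift $\widetilde u_{i,\ell,\mu}\in R$ of degree at most $c+1$. Then $\widetilde u_{i,\ell,\mu}^{\,2}-\widetilde u_{i,\ell,\mu}\in I_{E_{i,\ell}}$.

Next, form the left hand side of (\ref{constraint eq}) in $R$, using the elements $\widetilde\chi$ and $\widetilde u$. Consider its image in the factor $g$ of $R/I_{E_{a,b}}$. If $g\in G_s$, the image is zero since the constraint of the edge $(a,b,g)$ is satisfied. If $g\notin G_s$, it is zero since all the coefficients $\widetilde\chi_{a,b,U}$ vanish there. So this element is in $I_{E_{a,b}}$.

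All these elements have degree at most $7(c+1)$. By division, there are elements of $R$ of degree at most $8(c+1)=D$ that complete the identities (\ref{boolean eq}) and (\ref{constraint eq}) in $R$. Apply $\ev$ to everything. By Corollary \ref{ev coro}, the resulting proof string passes all the tests.

\textbf{Soundness:} Let
$$\varepsilon_0=\frac{1}{20q^3(1+32LC_0q^6)},$$
and assume that a proof string fails less than an $\varepsilon_0$ fraction of the tests. Then each of its functions is outside $\RS_D^6$ for less than an $\varepsilon_0$ fraction of the vertices. By Theorem \ref{ltc thm}(2), it is within distance $32C_0q^6\varepsilon_0$ of $\Code_D$. Replace each function by a nearest word of $\Code_D$. Now every identity fails on less than a $1/(20q^3)$ fraction of the squares. Both sides of every identity are in $\Code_{7D}$. By Theorem \ref{ltc thm}(1), all the identities hold on all the squares.

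On $S_{i,\ell,\gamma}$, the right hand side of (\ref{boolean eq}) vanishes. The restriction $u$ of $u_{i,\ell,\mu}$ to this set is a polynomial in $\RS_D^3$, and $u(u-1)$ vanishes on $\F_q^3$. Since $2D<q$, the polynomial $u(u-1)$ is zero. Hence $u$ is the constant $0$ or the constant $1$. Define the $\mu$-th bit of the label of $(i,\ell,\gamma)$ to be this constant.

At the square attached to an edge $(a,b,g)$, the right hand side of (\ref{constraint eq}) vanishes. There, $\ev(\widetilde\chi_{a,b,U})$ equals $\chi_{a,b,U}(g)$, and $\omega_1,\dots,\omega_6$ are the bits of the labels of the two ends. So the constraint of every edge is satisfied, and the system is satisfiable.

Last, replace each test by a 3CNF formula of constant size, using new auxiliary variables. Every failed test forces a violated clause. This gives a gap reduction of size $O(|\Gamma_s|)$.
\end{proof}

\section{New PCPs for circuits}\label{circuits sec}

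It remains to wire a circuit into $\Gamma_s$. Expanders on $N$ vertices are known to contain all graphs with $cN/\log N$ vertices and edges as minors, for a small constant $c$; see \cite{KR} and the argument of Krivelevich and Nenadov in \cite{Kriv}. We need a deterministic algorithm, so we include a version of that argument.

\begin{lemma}\label{minor lemma}
There is an absolute constant $C$ with the following property. Let $\Gamma$ be a $\frac18$-expander with $N$ vertices. Let $H$ be a graph with $n\geq1$ vertices and maximal degree at most $3$, where $Cn\log N\leq N$. Then one can find in polynomial time disjoint non-empty connected sets $B_v$ of vertices of $\Gamma$, one for each vertex $v$ of $H$, such that $\Gamma$ has an edge between $B_u$ and $B_v$ whenever $\{u,v\}$ is an edge of $H$.
\end{lemma}

\begin{proof}
Let $l$ be the least even integer with $(17/16)^{l/2}>N$. Choose $C$ so that $128n(2l+1)\leq N$. We maintain a set $I$ of vertices of $H$, and a partition of the vertices of $\Gamma$ into a discarded set $Z$, a free set $F$ and sets $B_v$ for $v\in I$. The following will hold throughout:
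\begin{enumerate}
\item The sets $B_v$, $v\in I$, have the required properties for the subgraph of $H$ spanned by $I$, and $|B_v|\leq2l+1$.
\item $|\partial Z\cap F|\leq|Z|/16$.
\item $|Z|\leq N/8$.
\end{enumerate}
By (1) and (3), $F$ is not empty. Initially $I$ and $Z$ are empty. While $I$ is not the whole vertex set of $H$, we perform the following step.

If some $B_v$ has no neighbor in $F$, move it to $Z$ and remove $v$ from $I$. Otherwise, choose $v\notin I$. For each neighbor $u\in I$ of $v$, choose a vertex of $F$ adjacent to $B_u$. If $v$ has no neighbor in $I$, choose one arbitrary vertex of $F$. At most three vertices have been chosen, and we consider their distances in the graph spanned by $F$.

If they are all within distance $l$ of the first one, let $B_v$ be the union of shortest paths from the first one to each of them. Remove $B_v$ from $F$ and add $v$ to $I$. If not, two of them have disjoint balls of radius $l/2$, and one of these balls has at most $N/2$ vertices. By the choice of $l$, a smaller ball $S$ with the same center satisfies $|\partial S\cap F|\leq|S|/16$. Move $S$ from $F$ to $Z$.

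Properties (1) and (2) are preserved in all cases. After a step, $|Z|\leq N/8+N/2\leq 3N/4$. By (\ref{vertex exp eq}), (1) and (2),
$$|Z|/8\leq|\partial Z|\leq|Z|/16+n(2l+1).$$
Thus $|Z|\leq16n(2l+1)\leq N/8$, so (3) is preserved as well. Each step enlarges $Z$ or $I$. The set $Z$ never shrinks, and $I$ shrinks only when $Z$ grows. Hence the process ends after at most $(N+1)(n+1)$ steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{circuit thm}]
Add copy gates to the circuit so that every gate, including the input gates, meets at most three wires. The number of gates remains $O(n)$. Let $H$ be the underlying graph. The label of a gate lists the values on its wires. The predicate of an edge requires that its two ends agree on the wires between them, and that each of the two labels is consistent with its gate. For the output gate, consistency includes that the output is $1$. Apart from the trivial case of an isolated output gate, this constraint system is satisfiable if and only if the circuit is.

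Take the least $s\geq2$ for which Lemma \ref{minor lemma} applies to $\Gamma_s$ and $H$. By Proposition \ref{expander prop}, $|\Gamma_s|=O(n\log n)$. Put the equality predicate on all the edges inside each $B_v$. For each edge $\{u,v\}$ of $H$, put its predicate on one edge between $B_u$ and $B_v$. Leave all the other edges unconstrained. The resulting system on $\Gamma_s$ is satisfiable if and only if the system on $H$ is. Now apply Theorem \ref{expander csp thm}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{final coro}]
A 3CNF formula with $v\geq2$ variables and $n$ distinct clauses has length $N\geq n\log_2v$, and $n\leq(2v+1)^3$. Hence $n\log n=O(N)$. The formula is computed by a circuit with $O(n)$ gates, so (1) follows from Theorem \ref{circuit thm}.

By the sparsification lemma \cite{IPZ}, the Exponential Time Hypothesis gives $\delta_0>0$ such that 3SAT with $n$ clauses cannot be decided in time $O(2^{\delta_0n})$. Theorem \ref{circuit thm} produces formulas with $S=O(n\log n)$ clauses, for which $S/\log S=O(n)$. This proves (2).
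\end{proof}

\end{document}
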